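\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Ann}{\operatorname{Ann}}

\title[Artin approximation along a Stein subspace]{Artin approximation and the formal principle along an arbitrary Stein subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass[2020]{32E10, 32C15, 13B40, 32E30}
\keywords{Artin approximation, Stein space, Formal principle, Singularity}

\begin{abstract}
We prove that a formal solution of analytic equations along a Stein subspace of a complex space agrees, to any given order, with a holomorphic solution defined near the whole subspace. It follows that the formal principle holds for every Stein subspace.
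\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $X$ be a complex space and $A$ a closed complex subspace with ideal sheaf $\cI$. Complex spaces are Hausdorff and have a countable topology. They need not be reduced, and their dimension may be unbounded. For $k\ge1$ let $A_k$ be the subspace defined by $\cI^k$. A \emph{space over $X$} is a complex space $Z$ with a holomorphic map $p:Z\to X$. It is \emph{submersive} at a point if $p$ is locally isomorphic there to a projection $X\times\C^d\to X$. A \emph{formal section} of $Z$ along $A$ is a sequence $\hat s=(\sigma_k)_{k\ge1}$ of holomorphic maps $\sigma_k:A_k\to Z$ over $X$, each extending the preceding one. We set $\sigma=\sigma_1$. If $Z\subset X\times\C^n$ is given by equations $F(x,y)=0$, a formal section is a solution $\hat y$ with components in $\varprojlim\cO(A_k)$.

\medskip
\noindent Artin's theorem \cite{Ar1} says that formal sections can be approximated by holomorphic ones when $A$ is a point. The global form of the problem asks for the same conclusion when $A$ is Stein. We solve it with no hypothesis on the singularities of $A$, $X$, $Z$ or $p$.

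\begin{theorem}
Let $A$ be a closed Stein subspace of $X$, let $Z$ be a space over $X$, and let $(\sigma_k)$ be a formal section of $Z$ along $A$. For every $k\ge1$ there is a holomorphic section $s$ of $Z$ on an open neighborhood of $A$ such that $s|_{A_k}=\sigma_k$.
\end{theorem}

\noindent For example, suppose that a system of entire equations $F(x,t,y)=0$, with $x\in\C^m$ and $t\in\C^d$, is solved by a divergent series $\sum y_\alpha(x)t^\alpha$ with entire coefficients. Then it has a holomorphic solution near $\C^m\times\{0\}$ with the same coefficients for $|\alpha|<k$.

\medskip
\noindent Applied to isomorphisms, Theorem 1.1 gives the \emph{formal principle} for Stein subspaces.

\begin{corollary}
Let $A\subset X$ and $A'\subset X'$ be closed Stein subspaces, and let $\phi_k:A_k\to A'_k$, $k\ge1$, be compatible isomorphisms. Then each $\phi_k$ extends to a biholomorphic map from a neighborhood of $A$ onto a neighborhood of $A'$. If $X$, $X'$ and all the $\phi_k$ lie over a complex space $S$, the extension can be chosen over $S$.
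\end{corollary}

\noindent Both statements remain true for the preimage of a Stein subspace under a proper flat map (Section 6). They fail for general $A$, by Arnold's example of an elliptic curve in a surface \cite{Arn}.

\medskip
\noindent If $Z$ is submersive along $\sigma(A)$, Theorem 1.1 follows from the Stein neighborhoods of Siu \cite{Siu} and the retractions of Docquier and Grauert \cite{DG}; see Forstneri\v c \cite[Proposition 4.1]{Fo}. The algebraic counterpart of Theorem 1.1, for excellent henselian pairs, was a problem of Artin. Elkik \cite{El} treated equations that are smooth off $A$, and Popescu \cite{Po} solved the general case; \cite{Ro} is a survey. Popescu's theorem was used over compact sets by Lempert \cite{Le} and by Coste, Ruiz and Shiota \cite{CRS} to obtain Nash approximations. In our setting it leads to a section near each compact subset of $A$. As far as we know, the existence of a section near all of $A$ was open for singular $Z$, even for linear subspaces $A$ of $\C^N$. The formal principle has mostly been studied for exceptional sets and modifications \cite{Gr,HR,Ko}, and for compact subspaces under positivity conditions \cite{CG,Hi,Hw}.

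\medskip
\noindent The obstacle is that $A$ is not compact. The rings of global functions are not Noetherian. A section found near a large compact set need not be close to one found near a smaller set, and the domains of these sections may shrink to $A$. We overcome this by changing $Z$ at every step of an exhaustion.

\medskip
\noindent The argument runs as follows. By Siu's theorem we may take $X$ and $Z$ to be Stein. A compact subset of a Stein space will be called \emph{convex} if it equals its holomorphically convex hull. Let $L\subset X$ be convex. A triple $(Z,\hat s,s)$ is \emph{admissible over $L$} if

\medskip
\noindent
i) $Z$ is a Stein space over $X$ and $\hat s$ is a formal section along $A$;\\
ii) $s$ is a holomorphic section on an open set $U\supset L$, and $s=\sigma$ on the complex space $A\cap U$;\\
iii) $Z$ is submersive at every point of $s(L)$.

\medskip
\noindent If $Z$ were also submersive along $\sigma(A)$, Runge approximation would let us enlarge $L$. The next proposition provides the missing submersivity over any compact part of $A$, without changing $s$ and without shrinking $L$.

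\begin{proposition}
Let $X$ be Stein, let $(Z,\hat s,s)$ be admissible over $L$, and let $K\subset A$ be compact. There are a triple $(Z',\hat s',s')$, admissible over $L$, and a map $\pi:Z'\to Z$ over $X$ such that $\pi\circ\hat s'=\hat s$, $\pi\circ s'=s$ near $L$, and $Z'$ is submersive at every point of $\sigma'(K)$.
\end{proposition}

\noindent Since $\hat s'$ is defined along all of $A$, the construction can be repeated. We get a tower $Z\leftarrow Z_1\leftarrow Z_2\leftarrow\cdots$ and sections of $Z_m$ over larger and larger sets. Their images in $Z$ converge on a neighborhood of $A$.

\medskip
\noindent{\bf Remark:} For empty $L$, Proposition 1.3 is a semiglobal form of P\l oski's theorem \cite{Pl}, which we derive from Popescu's. To keep $s$, we impose the new equations only modulo a high power of a function $\delta$ that vanishes where $Z$ is not submersive and has no zeros on $s(L)$. The computation is of the kind used by Tougeron \cite{To}, by Elkik \cite{El} and in the proof of Popescu's theorem. The linear version of this device, in which high order vanishing along an analytic set removes a cohomological obstruction, appears in \cite{Gr} and \cite[Proposition 1.3]{FOV}.

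\medskip
\noindent Section 2 proves Proposition 1.3, apart from the desingularization step, which occupies Section 3. Theorem 1.1 is deduced in Section 4. Section 5 gives Corollary 1.2 and some further consequences, and Section 6 treats proper flat maps.

\section{Proof of Proposition 1.3}

\noindent In Sections 2 and 3 the space $X$ is Stein. We use Cartan's Theorems A and B and the Oka--Weil theorem freely \cite{GR1}. For functions on $X\times\C^n$ we often omit the variable $x$, and $\partial f$ denotes the Jacobian matrix in the fiber variables. Four standard facts will be needed.

\medskip
\noindent (a) A coherent ideal on a Stein space that has no zeros on a convex set $\Sigma$ has a global section without zeros on $\Sigma$. Indeed, write $1=\sum a_ig_i$ near $\Sigma$, with global sections $g_i$ of the ideal, and approximate the $a_i$ by global functions.

\smallskip
\noindent (b) An increasing sequence of coherent ideals on a complex space is stationary over every compact set \cite[Chapter 5, \S6]{GR2}.

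\smallskip
\noindent (c) The inverse function theorem holds over $X$: a map between submersive spaces over $X$ is a local isomorphism wherever its differential along the fiber is bijective. Hence a subspace of $X\times\C^n$ is submersive exactly where it can be defined by functions $f_1,\dots,f_r$ with $\partial f$ of rank $r$.

\smallskip
\noindent (d) A holomorphic map that is injective on a compact set, and is a local isomorphism at each of its points, is an open embedding on a neighborhood of that set.

\medskip
\noindent The first lemma reduces matters to subspaces of $X\times\C^n$.

\begin{lemma}
Let $Z$ be a Stein space and $\Sigma\subset Z$ a compact set.

\noindent {\rm i)} There is a holomorphic map $y:Z\to\C^n$ that is an immersion at each point of $\Sigma$, whose first component $h$ has no zeros on $\Sigma$, and which is proper and injective on the subspace $Z_h$ defined by $\Ann(h)$.

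\noindent {\rm ii)} If $Z$ lies over $X$, there are a closed subspace $Z^\flat\subset X\times\C^n$ and a map $j:Z\to Z^\flat$ over $X$ that is an open embedding near $\Sigma$.
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ is convex. Let $Y$ be the union of the finitely many irreducible components of $Z$ that meet $\Sigma$, and let $\cN$ be the ideal of $Y$. As $Y$ is a neighborhood of $\Sigma$, some power $\cN^k$ vanishes near $\Sigma$. By (a), $\Ann(\cN^k)$ has a section $h$ without zeros on $\Sigma$. The set $Z_h$ is the support of $h$. It lies in $Y$, so it has finite dimension. By Narasimhan's theorem \cite{Na}, its reduction has a proper injective holomorphic map to a Euclidean space. Extend this map to $Z$. Then adjoin $h$, and finitely many functions that make it an immersion along $\Sigma$. This proves i).

For ii), put $j=(p,y)$. It is finite and injective on $Z_h$, so the kernel $\cJ$ of $\cO_{X\times\C^n}\to j_*\cO_{Z_h}$ is coherent. Let $Z^\flat$ be defined by $y_1\cJ$. This ideal pulls back into $h\Ann(h)=0$, so $j$ maps $Z$ to $Z^\flat$. For $z\in\Sigma$ the homomorphism $\cO_{Z^\flat,j(z)}\to\cO_{Z,z}=\cO_{Z_h,z}$ is injective by the definition of $\cJ$, and surjective because $y$ is an immersion. Now apply (d).
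\end{proof}

\noindent Next we use Elkik's idea of passing to the total space of the normal bundle, which turns a submersive space into a complete intersection.

\begin{lemma}
Let $Z\subset X\times\C^n$ be a closed subspace that is submersive along a convex set $\Sigma\subset Z$. There are a closed subspace $Z^+$ with $Z\times\{0\}\subset Z^+\subset Z\times\C^m$, sections $f=(f_1,\dots,f_m)$ of its ideal $\cJ^+$, a matrix $M$ and a function $\delta$, all holomorphic on $X\times\C^{n+m}$, such that $\delta$ has no zeros on $\Sigma\times\{0\}$ and
$$
\partial f\cdot M=\delta\,\mathrm{Id}_m,\qquad \delta\cJ^+\subset(f).
$$
\end{lemma}

\begin{proof}
Let $\cJ$ be the ideal of $Z$. Choose a column $F$ of $m$ global sections that generate $\cJ$ near $\Sigma$. Choose a global matrix $P$ with $PF=0$ whose rows generate the relations among the $F_i$ near $\Sigma$. Let $Z^+\subset Z\times\C^m$ be defined by $Pz=0$, where $z\in\C^m$.

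On a Stein neighborhood of $\Sigma$ in $Z$, the cokernel of the transpose of $P$ is the locally free sheaf $\cJ/\cJ^2$. Hence the kernel and the image of $P$ are direct summands there, and there is a holomorphic matrix $\Theta$ with $P\Theta P=P$. The matrix $\Theta P$ is a projection with kernel $N=\ker P=(\cJ/\cJ^2)^*$. By submersivity, $N$ is also the image of $\partial F$. Thus the block matrix $(\partial F,\ \Theta P)$ has rank $m$ on $\Sigma$. This remains true when $\Theta$ is replaced by a close approximation that is holomorphic on $X\times\C^n$. With this new $\Theta$, set
$$
f=F+\Theta Pz .
$$
The components of $f$ lie in $\cJ^+$, and $\partial f$ has rank $m$ on $\Sigma\times\{0\}$. So $\{f=0\}$ is submersive there, with fiber dimension $n$. The same holds for $Z^+$, which is the total space of $N$ over a neighborhood of $\Sigma$. By (c), the two spaces coincide near $\Sigma\times\{0\}$.

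It follows that the coherent ideal $\Ann(\cJ^+/(f))\cap\Ann(\operatorname{coker}\partial f)$ has no zeros on $\Sigma\times\{0\}$. Take a section $\delta$ as in (a). Theorem B gives $M$.
\end{proof}

\noindent The following statement will be proved in Section 3.

\begin{proposition}
Let $Z\subset X\times\C^n$ be a closed subspace with a formal section $\hat y$ along $A$, and let $K\subset A$ be compact. There is a closed subspace $T\subset Z\times\C^q$ with a formal section $(\hat y,\hat u)$ along $A$, such that $T$ is submersive at $(x,\hat y(x),\hat u(x))$ for every $x\in K$.
\end{proposition}

\begin{proof}[Proof of Proposition 1.3]
\emph{Step 1: preparation.} The hull of $K$ lies in $A$, so we may assume that $K$ is convex. Apply Lemma 2.1 to $s(L)\cup\sigma(K)$. If a space $Z''\to Z^\flat$ has the required properties for $(Z^\flat,j\hat s,js)$, then $Z\times_{Z^\flat}Z''$ has them for $(Z,\hat s,s)$. Indeed, it is Stein, both sections lift to it, and its projection to $Z''$ is a local isomorphism at the points in question. So we may assume that $Z$ is a closed subspace of $X\times\C^n$. We write $\cJ$ for its ideal and $\hat y$ for $\hat s$.

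The graph $s(L)$ is convex, because $s$ is a uniform limit on $L$ of maps $X\to\C^n$. Apply Lemma 2.2 to it, replace $(Z,\hat y,s)$ by $(Z^+,(\hat y,0),(s,0))$, and rename the fiber variables $y\in\C^n$. We now have $f_1,\dots,f_m\in\Gamma(\cJ)$, a matrix $M$, and a function $\delta$ without zeros on $s(L)$, with
\begin{equation}\label{e1}
\partial f\cdot M=\delta\,\mathrm{Id}_m,\qquad \delta\cJ\subset(f).
\end{equation}
In particular, $Z$ is submersive where $\delta\ne0$.

Take $T$ and $\hat u$ from Proposition 2.3 and put $\tau(x)=(x,\hat y(x),\hat u(x))$ for $x\in A$. Since $\tau$ is a closed embedding of $A$, the set $\tau(K)$ is convex. Apply Lemma 2.2 to $T$ and $\tau(K)$, replace $T$ by $T^+$, and include the new variables in $u\in\C^q$. We obtain sections $E=(E_1,\dots,E_r)$ of the ideal $\cJ_T$ of $T$, with $\partial E$ of rank $r$ on $\tau(K)$, and a function $\varepsilon$ without zeros on $\tau(K)$ such that $\varepsilon\cJ_T\subset(E)$. Since $T\subset Z\times\C^q$, Theorem B gives a holomorphic matrix $a$ with
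\begin{equation}\label{e2}
\varepsilon(y,u)f(y)=a(y,u)E(y,u)\qquad\text{on }X\times\C^{n+q}.
\end{equation}
By (b), we can fix $k\ge1$ such that
\begin{equation}\label{e3}
\Ann(\delta^k)=\Ann(\delta^{k+1})\quad\text{in }\cO_{T,t},\qquad t\in\tau(K).
\end{equation}

\medskip
\noindent\emph{Step 2: the space $Z'$.} Introduce variables $v\in\C^m$ and $\lambda\in\C^r$. From now on $\delta$ means $\delta(y)$. Put
$$
\eta=y+\delta^kM(y)v .
$$
Since $2k\ge k+1$, Taylor's formula and \eqref{e1} give
\begin{equation}\label{e4}
f(\eta)=f(y)+\delta^{k+1}\bigl(v+Q(y,v)\bigr),
\end{equation}
where $Q$ is holomorphic on $X\times\C^{n+m}$ and has components in the ideal $(v)^2$. Define
\begin{align*}
\Phi&=E(\eta,u)-\delta^{k+1}\lambda,\\
\Psi&=\varepsilon(\eta,u)\bigl(v+Q(y,v)\bigr)-a(\eta,u)\lambda .
\end{align*}
Equation \eqref{e2}, evaluated at $(\eta,u)$, and \eqref{e4} yield the identity
\begin{equation}\label{e5}
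\varepsilon(\eta,u)f(y)=a(\eta,u)\Phi-\delta^{k+1}\Psi .
\end{equation}
Let $Z'$ be the subspace of $Z\times\C^{q+m+r}$, with fiber coordinates $(y,u,v,\lambda)$, defined by $\Phi=\Psi=0$. Let $\pi$ be the projection to $Z$. The space $Z'$ is Stein, and $\hat s'=(\hat y,\hat u,0,0)$ is a formal section of it.

\medskip
\noindent\emph{Step 3: the lift of $s$.} On the part of $Z\times\C^{q+m+r}$ where $\delta\ne0$, identity \eqref{e5} shows that $\Psi=0$ follows from $\Phi=0$. The latter equation just determines $\lambda$. Hence
$$
Z'\cap\{\delta\ne0\}\cong(Z\cap\{\delta\ne0\})\times\C^{q+m},
$$
and this space is submersive. Choose $u^0\in\cO(X)^q$ with $u^0\equiv\hat u$ modulo $\cI$. Near $L$ set
$$
s'=\bigl(s,\ u^0,\ 0,\ \delta(s)^{-k-1}E(s,u^0)\bigr).
$$
This is a section of $Z'\cap\{\delta\ne0\}$ that lifts $s$. It agrees with $\sigma'$ on $A$, because $E(s,u^0)\equiv E(\hat y,\hat u)=0$ modulo $\cI$. So $(Z',\hat s',s')$ is admissible over $L$.

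\medskip
\noindent\emph{Step 4: submersivity over $K$.} Fix $t\in\tau(K)$ and let $b=(t,0,0)$. Let $W$ be the subspace of $X\times\C^{n+q+m+r}$ defined by $\Phi=\Psi=0$ alone. We show that $W$ is submersive at $b$, and then that $Z'=W$ near $b$.

Near $t$ we have $T=\{E=0\}$. Choose $n+q-r$ linear functions $\zeta$ of $(y,u)$ such that $(\zeta,E)$ are fiber coordinates at $t$. Let $\kappa$ be the local retraction onto $T$ that preserves $x$ and $\zeta$. At $b$ the differentials along the fiber are
\begin{gather*}
d\eta=dy+\delta^kM\,dv,\qquad d\Psi=\varepsilon\,dv-a\,d\lambda,\\
d\Phi=\partial E\cdot(d\eta,du)-\delta^{k+1}d\lambda .
\end{gather*}
A vector annihilated by $d\lambda$ and $d\Psi$ has $dv=0$. If it is also annihilated by $d\Phi$ and by the differential of $\zeta(\eta,u)$, it is zero. Therefore $(\zeta(\eta,u),\lambda,\Phi,\Psi)$ are fiber coordinates at $b$, and
\begin{equation}\label{e6}
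(\kappa(\eta,u),\lambda):W\longrightarrow T\times\C^r
\end{equation}
is a local isomorphism at $b$. In particular, $W$ is submersive at $b$.

We now compute in $\cO_{W,b}$, with maximal ideal $\fm$. Let $y'$ be the $y$-component of $\kappa(\eta,u)$. The components of $y'-\eta$ lie in the ideal generated by $E(\eta,u)=\delta^{k+1}\lambda$. Those of $\eta-y$ lie in the ideal generated by $\delta^kv$. Thus
\begin{equation}\label{e7}
y'\equiv y\pmod{\delta^k\fm}.
\end{equation}
As $k\ge1$, it follows that $\delta(y')$ is a unit multiple of $\delta$. By \eqref{e6}, $\cO_{W,b}$ is flat over $\cO_{T,t}$, and the function $\delta$ on $T$ pulls back to $\delta(y')$. So \eqref{e3} implies that $\Ann(\delta^k)=\Ann(\delta^{k+1})$ in $\cO_{W,b}$.

Let $g$ be a germ of $\cJ$ at $\pi(b)$. Then $g(y')=0$, since $T\subset Z\times\C^q$. By \eqref{e7}, $g(y)=\delta^kc$ for some $c\in\cO_{W,b}$. On the other hand $f(y)=0$ by \eqref{e5}, so $\delta g(y)=0$ by \eqref{e1}. Hence $\delta^{k+1}c=0$, and therefore $g(y)=\delta^kc=0$. This shows that $\cJ\cO_{W,b}=0$, that is, $Z'=W$ near $b$.
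\end{proof}

\section{N\'eron desingularization over a compact subset of $A$}

\noindent A homomorphism of Noetherian rings is \emph{regular} if it is flat with geometrically regular fibers. Popescu's theorem (\cite{Po}, \cite[Tag 07GC]{St}) states that the target of a regular homomorphism is a filtered colimit of smooth algebras over the source. The space $T$ and its formal section must be defined along all of $A$. We therefore apply the theorem to localizations of global rings.

\medskip
\noindent Put $R=\cO(X)$ and $\hat R=\varprojlim\cO(A_k)$. For a convex set $K\subset A$, let $R_K$ and $\hat R_K$ be the rings obtained by inverting the elements that have no zeros on $K$. The linear theory of formal complex spaces is developed in \cite{Bi}; we prove directly the part that we need.

\begin{lemma}
The rings $R_K$ and $\hat R_K$ are Noetherian, and $R_K\to\hat R_K$ is regular.
\end{lemma}

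\begin{proof}
For a coherent sheaf $\cF$ on $X$ put $\cF_K=\Gamma(X,\cF)\otimes_RR_K$. This functor is exact. Moreover $\cF_K=0$ if and only if $\cF_x=0$ for all $x\in K$. One direction is Theorem A, and the other is (a) applied to the annihilator of a section. So an inclusion $\cF'\subset\cF$ gives $\cF'_K=\cF_K$ exactly when the stalks agree on $K$.

Together with (b), this shows that increasing sequences of finitely generated ideals of $R_K$ are stationary. Hence $R_K$ is Noetherian. By (a), its maximal ideals correspond to the points of $K$. Let $\fa=\cI_K$. Finitely many global sections generate $\cI$ on $K$, so $(\cI^k)_K=\fa^k$. Let $\Lambda$ be the $\fa$-adic completion of $R_K$. It is Noetherian, and $\Lambda/\fa^k\Lambda=(\cO/\cI^k)_K$. An element of $\hat R$ without zeros on $K$ is a unit modulo $\fa\Lambda$, hence a unit of $\Lambda$. We get homomorphisms
$$
R_K\longrightarrow\hat R_K\longrightarrow\Lambda .
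$$

\medskip
\noindent\emph{The composite is regular.} By \cite[Tag 0AH2]{St} it suffices to show that $R_K$ is a G-ring. This can be checked on the local rings $R_{\{x\}}$, $x\in K$ \cite[Theorem 32.4]{M2}. If $X=\C^n$, then $R_{\{x\}}$ is a regular local ring of dimension $n$ with residue field $\C$, since its completion is a power series ring. It has derivations $D_i$ and elements $z_j$ with $D_iz_j=\delta_{ij}$. Such a $\C$-algebra is excellent \cite[Theorem 102]{M1}. For general $X$, take $y:X\to\C^n$ and $h$ from Lemma 2.1 i), with $\Sigma=\{x\}$. The sheaf $y_*\cO_{X_h}$ is coherent, and $\cO_{\C^n}\to y_*\cO_{X_h}$ is onto at $y(x)$. So $(y_*\cO_{X_h})_{\{y(x)\}}$ is a quotient of the excellent ring $\cO(\C^n)_{\{y(x)\}}$. As $h(x)\ne0$, the ring $R_{\{x\}}$ is a localization of this quotient, and it is excellent too.

\medskip
\noindent\emph{Every finitely generated ideal $\mathfrak b$ of $\hat R_K$ is the preimage of $\mathfrak b\Lambda$.} Let $b_0,\dots,b_r\in\hat R$, with $b_0\in(b_1,\dots,b_r)\Lambda$. We must find a relation $\sum c_ib_i=0$ in $\hat R$ in which $c_0$ has no zeros on $K$. Let $\cN_l\subset(\cO/\cI^l)^{r+1}$ be the sheaf of relations among the $b_i$ modulo $\cI^l$. For $l\ge k$ let $\cN_{k,l}$ be its image in $\cN_k$.

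By the Artin--Rees lemma in $\Lambda$, there is $e$ such that every relation modulo $\fa^{k+e}\Lambda$ is congruent modulo $\fa^k\Lambda$ to an exact relation over $\Lambda$. So for $l\ge k+e$, the module $(\cN_{k,l})_K$ consists of the reductions of exact relations. Hence the stalks of $\cN_{k,l}$ on $K$ do not depend on $l\ge k+e$. The same reasoning applies to every convex subset of $A$, with its own $e$. Therefore the sheaves $\cM_k=\bigcap_l\cN_{k,l}$ are coherent, and the maps $\cM_{k+1}\to\cM_k$ are onto. By Theorem B, each global section of $\cM_1$ lifts to an exact relation over $\hat R$.

There is a relation over $\Lambda$ with $c_0=1$. So the image of $\cM_1$ under $c\mapsto c_0$ is a coherent ideal on $A$ without zeros on $K$. By (a) and Theorem B, $\cM_1$ has a global section for which $c_0$ has no zeros on $K$. Its lift is the required relation.

\medskip
\noindent Since $\Lambda$ is Noetherian, it follows that $\hat R_K$ is Noetherian. It also follows that the surjections $\hat R_K/\fa^k\hat R_K\to\Lambda/\fa^k\Lambda$ are injective. Thus $\Lambda$ is the $\fa$-adic completion of $\hat R_K$, and it is flat over $\hat R_K$. It is faithfully flat, because proper ideals extend to proper ideals. Regularity now descends from $R_K\to\Lambda$ to $R_K\to\hat R_K$ \cite[Theorem 32.1]{M2}.
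\end{proof}

\begin{proof}[Proof of Proposition 2.3]
We may assume that $K$ is convex and nonempty.

\medskip
\noindent\emph{Polynomial equations.} Suppose first that $Z$ is defined by finitely many polynomials $F\in R[y]$. By Lemma 3.1 and Popescu's theorem, the map $R_K[y]/(F)\to\hat R_K$ given by $\hat y$ factors through a smooth $R_K$-algebra $C$. Let $y,c_1,\dots,c_l$ generate $C$. Write the images of the $c_i$ as $\hat v_i/\hat w$, where $\hat v_i,\hat w\in\hat R$ and $\hat w$ has no zeros on $K$. Setting $v_i=wc_i$, we get a presentation
$$
C[w,w^{-1}]=R_K[y,v,w,w^{-1}]/(H),
$$
where $H$ is a finite family in $R[y,v,w]$. Then $H(\hat y,\hat v,\hat w)=0$ in $\hat R_K$. Hence $\hat zH(\hat y,\hat v,\hat w)=0$ in $\hat R$, for some $\hat z\in\hat R$ without zeros on $K$. Let $T$ be defined by
$$
F(y)=0,\qquad zH(y,v,w)=0 .
$$
It has the formal section $(\hat y,\hat v,\hat w,\hat z)$. After inverting $wz$, these equations define the smooth $R_K$-algebra $C[w^{\pm1},z^{\pm1}]$. By the Jacobian criterion and (c), $T$ is submersive at every point over $K$ where $wz\ne0$. This includes the points of the formal section.

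\medskip
\noindent\emph{Analytic equations.} We use the familiar device of treating $y$ as an independent variable. Let $\sigma(x)=(x,\hat y(x))$ on $A$. Let $F$ be a finite column of global sections of the ideal of $Z$ that generate it near $\sigma(K)$. By Theorem B,
$$
F(x,y)-F(x,\eta)=G(x,y,\eta)(y-\eta)
$$
with a matrix $G$ holomorphic on $X\times\C^{2n}$. Put $X'=X\times\C^n$, and let $A'=\sigma(A)$ be the graph of $\sigma$, a closed subspace of $X'$. Consider the system
\begin{equation}\label{e8}
F(x,y)=\Gamma\,(y-\eta)
\end{equation}
in an unknown vector $\eta$ and an unknown matrix $\Gamma$. It is polynomial over $\cO(X')$. It has the formal solution $\hat\eta=\hat y(x)$, $\hat\Gamma=G(x,y,\hat y(x))$ along $A'$. The first case gives a closed subspace $T'\subset X'\times\C^q$, whose fiber coordinates include $\eta$ and $\Gamma$ and satisfy \eqref{e8}. It also gives a formal section $\hat t'$ along $A'$ that lifts $(\hat\eta,\hat\Gamma)$, such that $T'$ is submersive over $X'$ along $\hat t'(\sigma(K))$. Set
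$$
T=T'\cap\{\eta=y\}\cap(Z\times\C^q).
$$
The graph of $\hat y$ maps $A_k$ into $A'_k$. Its composite with $\hat t'$ is therefore a formal section of $T$ over $X$ that lifts $\hat y$.

Let $x\in K$ and $t=\hat t'(\sigma(x))$. By \eqref{e8}, $T=T'\cap\{\eta=y\}$ near $t$, and $T'$ is submersive over $X$ there. Restrict $\hat t'$ to the first order neighborhood of $\sigma(x)$ in $\{x\}\times\C^n$. Since $\hat\eta$ does not depend on $y$, we obtain tangent vectors to the fiber of $T'\to X$ on which $d\eta=0$ and $dy$ is arbitrary. Hence $d(y-\eta)$ has rank $n$ on this fiber at $t$. By (c), $T$ is submersive over $X$ at $t$.
\end{proof}

\section{Proof of Theorem 1.1}

\noindent A \emph{chart} of $Z$ is a closed embedding of an open subset of $Z$ into an open subset of some $\C^N$. A sequence of sections \emph{converges} if it converges locally uniformly and its components in charts converge in the canonical Fr\'echet topology of $\cO_X$. For reduced $X$ the second condition follows from the first. By the open mapping theorem, a convergent sequence of functions on $X$ is locally the restriction of a convergent sequence on an ambient polydisc. So composition with a holomorphic map preserves convergence.

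\medskip
\noindent The Runge step is the argument of \cite[Proposition 4.1]{Fo}. We include it because our spaces need not be reduced.

\begin{lemma}
Let $X$ be Stein, let $(Z,\hat s,s)$ be admissible over $L$, and let $D\supset L$ be convex. Put $K=A\cap D$ and assume that $Z$ is submersive along $\sigma(K)$. Then $L\cup K$ is convex. Moreover, there are an open set $V\supset L$ and holomorphic sections $s^\nu$ on open sets $U^\nu\supset V\cup K$ such that $s^\nu=\sigma$ on $A\cap U^\nu$, $Z$ is submersive along $s^\nu(U^\nu)$, and $s^\nu\to s$ on $V$.
\end{lemma}

\begin{proof}
The hull of $L\cup K$ lies in $D$. If $x\notin L\cup A$, choose $g\in\Gamma(X,\cI)$ and $\varphi\in\cO(X)$ with $g(x)=\varphi(x)=1$ and $|\varphi|<1$ on $L$. For large $l$ the function $g\varphi^l$ shows that $x$ is not in the hull. So $L\cup K$ is convex.

Put $\Sigma=s(L)\cup\sigma(K)$, and suppose first that $Z$ is closed in $X\times\C^n$. Extend $\sigma$ to a map $y^0:X\to\C^n$. On a small Stein Runge neighborhood of $L$, write $s=y^0+\sum g_ic_i$, with finitely many $g_i\in\Gamma(X,\cI)$ and holomorphic vectors $c_i$. Approximating the $c_i$, we obtain maps $y^\nu:X\to\C^n$ that equal $\sigma$ on $A$ and converge to $s$ on this neighborhood.

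The functions $y-y^\nu(x)$ tend to zero uniformly on $\Sigma$, hence on its hull. The hull lies over $L\cup K$, so it equals $\Sigma$. Thus $\Sigma$ has arbitrarily small Stein neighborhoods $\Omega$ in $Z$, and we take one that is submersive. The relative tangent bundle of $\Omega$ has a complement $N$ in $\Omega\times\C^n$. By (c) and (d), the map $N\to X\times\C^n$, $(x,y,w)\mapsto(x,y+w)$, is an open embedding near $\Sigma$. This gives a neighborhood $W$ of $\Sigma$ in $X\times\C^n$ and a map $\kappa:W\to\Omega$ over $X$ that is the identity on $W\cap Z$. Define
$$
s^\nu(x)=\kappa(x,y^\nu(x))\quad\text{on}\quad U^\nu=\{x:(x,y^\nu(x))\in W\}.
$$
If $V$ is a small neighborhood of $L$, these sections have the stated properties for all large $\nu$.

In general, take $j:Z\to Z^\flat$ from Lemma 2.1, and a neighborhood $\Omega_0$ of $\Sigma$ on which $j$ is an open embedding. Carry out the construction in $Z^\flat$, with $\Omega\subset j(\Omega_0)$ and $s(V)\subset\Omega_0$. Then compose with $(j|_{\Omega_0})^{-1}$ and remove from $U^\nu$ the closed set $\{x\in A:\sigma(x)\notin\Omega_0\}$.
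\end{proof}

\begin{proof}[Proof of Theorem 1.1]
The space $A_k$ is Stein and has the same formal sections as $A$, so we may take $k=1$. A closed Stein subspace of a complex space has a Stein open neighborhood (\cite{Siu}; for nonreduced spaces see \cite[Theorem 2.1]{Fo}). Applying this to $A\subset X$, and then to $\sigma(A)\subset Z$, we may assume that $X$ and $Z$ are Stein. Exhaust $X$ by convex sets $D_m\subset\operatorname{int}D_{m+1}$, $m\ge0$.

We construct convex sets $L_m\subset D_m$, triples $(Z_m,\hat s_m,s_m)$ admissible over $L_m$, and maps $\pi_m:Z_m\to Z$ over $X$, such that $\pi_m\circ\hat s_m=\hat s$ and
\begin{equation}\label{e9}
L_m\cup(A\cap D_m)\subset\operatorname{int}L_{m+1}.
\end{equation}
Start with $L_0=\emptyset$, $Z_0=Z$ and $\hat s_0=\hat s$. Given the objects with index $m$, apply Proposition 1.3 with $K=A\cap D_m$. This gives $Z_{m+1}$, $\hat s_{m+1}$, $\pi_{m+1}$ and a lift of $s_m$. Lemma 4.1, with $D=D_m$, approximates this lift by sections $s^\nu$. Put $s_{m+1}=s^\nu$ for a large $\nu$, to be specified below. Let $L_{m+1}$ be a convex neighborhood of the convex set $L_m\cup K$ inside $U^\nu\cap D_{m+1}$.

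The sections $t_m=\pi_m\circ s_m$ of $Z$ agree with $\sigma$ on $A$. Once $t_m$ is chosen, $m\ge1$, cover $L_{m-1}$ by finitely many open sets $V\Subset\operatorname{int}L_m$ such that $t_m(\overline V)$ lies in the interior of a compact subset $C_V$ of a chart. For each such $V$ fix a complete metric on the corresponding Fr\'echet space $\cO(V)^N$. Only finitely many sets $V$ have been selected when we come to choose $s_{m+1}$, and all of them lie in $L_m$. We take $\nu$ so large that, for each of them, $t_{m+1}(\overline V)\subset\operatorname{int}C_V$ and the distance from $t_{m+1}$ to $t_m$ in $\cO(V)^N$ is less than $2^{-m}$.

On each selected $V$ the sequence $t_m$ then converges to a holomorphic map with values in $C_V$. The equations of $Z$ in the chart, and the identities $p\circ t_m=\mathrm{id}$ and $t_m|_A=\sigma$, pass to the limit. The limits agree on overlaps. By \eqref{e9}, the selected sets cover $A$. We have obtained a holomorphic section on a neighborhood of $A$ that extends $\sigma$.
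\end{proof}

\section{Applications of Theorem 1.1}

\begin{proof}[Proof of Corollary 1.2]
We may assume that $k\ge2$, and we take $S$ to be a point if it is not given. Theorem 1.1 for $Z=X\times_SX'$ extends $\phi_k$ to a holomorphic map $\phi$ over $S$ from a neighborhood of $A$ to $X'$.

Let $x\in A$ and $x'=\phi(x)$. The sequence $(\phi_l)$ induces an isomorphism $\alpha$ from the completion of the local ring $\cO_{X',x'}$ onto that of $\cO_{X,x}$. The homomorphism $\beta$ induced by $\phi$ agrees with $\alpha$ modulo the square of the maximal ideal. So $\alpha^{-1}\beta$ is a surjective endomorphism of a Noetherian ring, hence bijective. It follows that $\phi$ is a local isomorphism at $x$.

Shrink the domain so that $\phi$ is a local isomorphism everywhere. Then $\phi_1^{-1}$ is a continuous section of the local homeomorphism $\phi$ over the closed subset $A'$ of the paracompact space $X'$. It extends to a continuous section over an open neighborhood of $A'$. This section has open image, and it is a holomorphic inverse of $\phi$ on that image.
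\end{proof}

\noindent In particular, if a holomorphic map $X\to S$ is formally a product along a Stein fiber, then it is a product in a neighborhood of that fiber. The singularities of the fiber need not be isolated. Taking $Z=X\times Y$ in Theorem 1.1 gives an extension theorem for maps into singular spaces.

\begin{corollary}
Let $A\subset X$ be a closed Stein subspace and $Y$ any complex space. A holomorphic map $A\to Y$ extends to a neighborhood of $A$ if and only if it has compatible extensions to all $A_k$. In particular, $A$ is a holomorphic retract of a neighborhood if and only if there are compatible retractions $A_k\to A$.
\end{corollary}

\noindent We can also produce convergent deformations. Let $(S,0)$ be a germ of a complex space, and let $S_k$ be defined by the $k$-th power of the maximal ideal.

\begin{corollary}
Let $Y_1\subset\C^n$ be a closed subspace with a global presentation $\cO^l\to\cO^m\to\cO\to\cO_{Y_1}\to0$. Let $Y_k\to S_k$, $k\ge1$, be compatible flat deformations of $Y_1$. For every $k$ there is a flat deformation of $Y_1$ over $(S,0)$ that induces $Y_k$.
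\end{corollary}

\begin{proof}
By Theorem B the embedding lifts to compatible closed embeddings $Y_k\subset\C^n\times S_k$. By flatness and Theorem B, the column $F$ of generators and the matrix $P$ of relations lift compatibly too. They form a formal solution of $PF=0$ along $\C^n\times\{0\}\subset\C^n\times S$. Approximate it to order $k$ by Theorem 1.1. The resulting space $\{F=0\}$ induces $Y_k$. It is flat over $S$ along $Y_1$, because all relations lift, and hence it is flat near $Y_1$.
\end{proof}

\noindent{\bf Remark:} The compatibility of the $\sigma_k$ cannot be omitted from Theorem 1.1. The following example is of the type found by Spivakovsky for henselian pairs \cite{Sp}. On $\C^2$, with $A=\{t=0\}$, consider
$$
y_1^2=(x^2+t)\bigl(1+(x-1)y_2\bigr)^2 .
$$
Modulo $t^k$ it is solved by the polynomials $y_2=(x^{2k}-1)/(x-1)$ and $y_1=\sum_{j<k}\binom{1/2}{j}x^{2k+1-2j}t^j$. There is no solution in $\cO(\C)[[t]]$. Indeed, $1+(x-1)y_2$ would be a nonzero element of $\C[[x,t]]$, and $x^2+t$ is prime in that factorial ring.

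\section{Generalizations}

\noindent The subspace $A$ may contain compact analytic sets of positive dimension, provided that they are fibers of a proper flat map.

\begin{theorem}
Let $g:X\to S$ be proper and flat, let $B\subset S$ be a closed Stein subspace, and let $A=g^{-1}(B)$. Then the conclusion of Theorem 1.1 holds for every space $Z$ over $X$. The conclusion of Corollary 1.2 holds for every closed subspace $A'$ of any complex space $X'$.
\end{theorem}

\begin{proof}
By Pourcin's theorem \cite{Pou}, there is a Hausdorff complex space over $S$ that represents the following functor: to a space $T$ over $S$ it assigns the closed subspaces of $Z\times_ST$ that are proper and flat over $T$. The condition that such a subspace project isomorphically onto $X\times_ST$ is open on $T$. Since $g$ is proper and flat, we obtain a space $H$ over $S$ such that maps $T\to H$ over $S$ correspond to maps $X\times_ST\to Z$ over $X$.

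We have $A_k=X\times_SB_k$. So a formal section of $Z$ along $A$ is a formal section of $H$ along $B$. Replace $H$ by a neighborhood of the image of $B$ that has a countable topology, and apply Theorem 1.1. A section of $H$ over a neighborhood $U$ of $B$ gives the required section of $Z$ over $g^{-1}(U)$. The proof of Corollary 1.2 used only the conclusion of Theorem 1.1, so it applies unchanged.
\end{proof}

\noindent Theorem 6.1 covers every proper surjection $X\to S$ of connected complex manifolds whose fibers all have dimension $\dim X-\dim S$, however singular the fibers and $B$ may be. We do not know whether flatness can be dropped.

\end{document}
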